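# Non-uniqueness below the energy space for the periodic modified Benjamin–Ono equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** The focusing modified Benjamin–Ono equation on the circle is locally well-posed in $H^s$ for $s\ge 1/2$, and it has solutions with a priori bounds for $s>1/4$. We prove that it is ill-posed for every $s<1/2$. For a dense set of data there is a continuum of solutions. These solutions are Hölder continuous in space of every order below $1/2$, and they are strong limits of smooth solutions. Thus $1/2$ is the exact threshold for well-posedness, although the scaling exponent is $0$.

## 1. Introduction

We consider real solutions of the focusing equation
$$u_t+Hu_{xx}=u^2u_x,\qquad x\in\mathbb T=\mathbb R/2\pi\mathbb Z,\tag{1.1}$$
where $H$ has symbol $-i\operatorname{sgn}n$.

**Previous results.** Guo, Lin and Molinet [GLM] proved local well-posedness in $H^s(\mathbb T)$ for $s\ge1/2$. Kishimoto [K] proved unconditional uniqueness for $s>1/2$. Schippa [S] proved a priori estimates and existence for $s>1/4$, obtaining solutions as strong limits of smooth solutions. Uniqueness and continuous dependence below $H^{1/2}$ were left open. On the line, well-posedness is known for $s\ge 1/2$ [KT] and a priori bounds for $s>1/4$ [G]; see [By] for the current status.

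The known failure of *uniform* continuity below $H^{1/2}$ does not decide the question. The periodic derivative NLS has the same defect, and the same a priori estimates [S]. It is nevertheless well-posed for $s\ge1/6$ and mass below $4\pi$ [KNV].

**The result.** Write $\|f\|_{A^s}=\sum(1+|n|)^s|\hat f(n)|$ and $A=A^0$. Then $A^s\subset H^s\cap C^s$ for $0<s<1$.

**Theorem 1.** *Let $\Phi$ be a real trigonometric polynomial. There is $T>0$ such that, for every $s_0<1/2$ and $\delta>0$, equation (1.1) has two real solutions*
$$u,\tilde u\in\bigcap_{s<1/2}C([0,T];A^s)$$
*with the following properties.*

1. *$u(0)=\tilde u(0)$ and $\|u(0)-\Phi\|_{A^{s_0}}<\delta$.*
2. *They do not coincide on any interval $[0,T']$ with $T'>0$.*
3. *Each is a limit of smooth solutions of (1.1), in $C([0,T];A^s)$ for every $s<1/2$.*

*There is in fact a continuum of solutions with this datum and property 3.*

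The following is immediate from Theorem 1 and [GLM].

**Corollary 2.** *Let $s<1/2$. Uniqueness in $C_tH^s$ fails for a dense set of data in $H^s$. The smooth solution map has no continuous extension $O\to\mathcal D'((0,T')\times\mathbb T)$, for any nonempty open $O\subset H^s$ and any $T'>0$. Hence (1.1) is locally well-posed in $H^s(\mathbb T)$ if and only if $s\ge1/2$.*

Earlier non-uniqueness theorems for related periodic equations [Ch, GMPR, P] concern singular solutions, whose nonlinearity is defined in a generalized sense. Our solutions are continuous functions of subcritical regularity, and they conserve the $L^2$ norm. The proof uses both the focusing sign and periodicity. We make no claim about the defocusing equation or the line.

**The mechanism.** The datum contains waves of widely separated frequencies $N_k$ and amplitudes $\sqrt{\lambda_k/N_k}$, where $\lambda_k=N_k^{o(1)}$ tends to infinity. The envelope of the $k$-th wave nearly solves the focusing cubic NLS. The wave is therefore modulationally unstable [BF], with growth rate $\lambda_k$.

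We add small auxiliary waves so that a six-wave resonance makes wave $k+1$ push on the most unstable mode of wave $k$. The data can be chosen so that all pushes are balanced and no wave breaks up. If wave $k+1$ does break up, mass conservation forces its push to weaken, and wave $k$ breaks up soon afterwards. The delays are summable, so this chain can start at infinite frequency at time zero.

A finite-time inverse cascade of errors was proposed by Lorenz [L]. Lacunary data were used for Navier–Stokes non-uniqueness by Coiculescu and Palasek [CP]. We also use corrected energies [CKSTT, G, S], the gauge transform [T, GLM], the slow manifold iteration [M], wave action [Wh], and Ważewski's retraction argument [W]. The only well-posedness result needed in the proof is the classical one for smooth data.

## 2. Notation and initial data

Let $\langle f\rangle$ be the mean of $f$, and $\|f\|_2^2=\langle|f|^2\rangle$. Let $\partial^{-1}f$ be the mean-zero primitive of $f-\langle f\rangle$, and $|D|=H\partial_x$. Fourier projections are sharp: $P_{\le K}$ and $P_{>K}$ refer to $|n|$, and $P_+$ to $n>0$.

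The space $A$ is an algebra, it acts on $L^2$, and bounded Fourier multipliers act on it. If $S$ has degree $d$ and $\|S\|_A\le C$, then
$$\|e^{iS}\|_A\le e^C,\qquad \|P_{>jd}e^{iS}\|_A\le\sum_{l>j}C^l/l!.\tag{2.1}$$

The mass $\mu=\langle u^2\rangle$ is conserved. Replacing $u$ by $u(t,x-\mu t)$, we work with
$$u_t+Hu_{xx}=\partial_x(u^3/3-\mu u).\tag{2.2}$$

**Scales.** Fix a large $\nu_0$ and put $\nu_{k+1}=\nu_k^{10}$. Let $J_k$ be the power of $2$ in $[e^{\sqrt{\nu_k}},2e^{\sqrt{\nu_k}})$. Integers $N_k\in[e^{\nu_k},2e^{\nu_k}]$ are chosen below, with $N_0$ arbitrary. Put
$$\lambda_k=J_k^2,\quad t_k=\lambda_k^{-9/10},\quad L_k=N_k^{1/100},\quad\beta_k=N_k^{-1/50},\quad\theta_k=N_k^{-1/10}.$$
When a *level* $k\ge1$ is fixed, we drop its index and write $M=N_{k-1}$, $J'=J_{k-1}$. Then
$$\log N_{k+1}\le M,\qquad M=\lambda^{o(1)},\qquad\lambda=N^{o(1)}.\tag{2.3}$$
In particular $\lambda_kt_{k+1}\le1$, and $e^{-\lambda_kt_k}$ is smaller than any fixed power of $1/N_{k+1}$.

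Constants in $\lesssim$ depend only on $\Phi$ and on fixed exponents. We write $X\preceq Y$ for $X\le N^{o(1)}Y$. **The symbols $O(Y)$ and $O_E(Y)$ denote terms whose size, or $E$-norm, is $\preceq Y$.** "Negligible" means $O(N^{-50})$. All estimates are uniform in time, in the level and in the data below.

**Auxiliary frequencies.** Let $a_+\asymp e^{0.3\nu}$ be a power of $3$, and $a_-\asymp e^{0.4\nu}$ a power of $5$. By the Chinese remainder theorem we can choose $N$ so that
$$a_\pm b_\pm=\pm J'(N-M)+(J'^2-\lambda)/2\tag{2.4}$$
with integers $b_\pm$. Then $|b_+|=N^{0.7+o(1)}$ and $|b_-|=N^{0.6+o(1)}$. Let $\mathcal F$ consist of the six numbers
$$a_\pm\pm J',\qquad b_\pm\pm J',\qquad a_\pm+b_\pm\pm J'\qquad\text{(matching signs)}.$$

**Admissible data.** Choose $k_*\ge1$. For $1\le k\le k_*$ choose a complex trigonometric polynomial $\zeta_k$ of degree at most $2J_k$ with $\|\zeta_k\|_A\le1$. Starting from $u^{(0)}=\Phi$, define
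$$
\begin{aligned}
z^{\rm in}&=\sqrt\lambda+\zeta_k+\beta\sum_{j\in\mathcal F}e^{ijx},\\
q^{\rm in}&=N^{-1/2}e^{iNx}z^{\rm in}\,P_{\le L}\exp\big(\tfrac i2\partial^{-1}[(u^{(k-1)})^2]\big),\\
u^{(k)}&=u^{(k-1)}+2\operatorname{Re}\big(q^{\rm in}+N^{-1}u^{(k-1)}(q^{\rm in})^2\big).
\end{aligned}
$$
By induction, $u^{(k)}$ has degree at most $3N$, and
$$\|u^{(k)}-u^{(k-1)}\|_{A^s}\lesssim\sqrt\lambda\,N^{s-1/2}.\tag{2.5}$$
The smooth solution of (2.2) with datum $u^{(k_*)}$ is called *admissible*.

## 3. Frequency localization

**Lemma 3.** *Let $u$ be a smooth solution on $[0,T']$, $T'\le1$, with $\|u\|_A\lesssim1$. Let $1\le K_0\le B/100$ and $B\le K$. Let $\chi:\mathbb R\to[0,1]$ be smooth and even, with $|\chi^{(j)}|\lesssim B^{-j}$ for $j\le2$. Suppose $\chi=0$ on $[-B,B]$ and $\chi=1$ outside $[-K,K]$. Let $\Gamma=-\Gamma$ contain $[-K_0,K_0]$, and suppose $\chi$ vanishes near the five-fold sumset $5\Gamma$. Then the change of $\sum\chi(n)|\hat u(n)|^2$ on $[0,T']$ is at most*
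$$C\Big(\frac KB\Big)^2\Big(\frac{K_0}B+\sup_t\|P_{>K_0}u\|_A\Big)\sup_t\|P_{\Gamma^c}u\|_2^2 .$$

*Proof.* Put $f(n)=n\chi(n)$. Then $|f'|\lesssim K/B$ and $|f''|\lesssim K/B^2$, and $f''=0$ outside $[-K,K]$. On $n_1+\dots+n_4=0$ we define an even symmetric symbol $b$ with
$$\sum f(n_i)=b\sum n_i|n_i|.$$

If the frequencies are $a,\ a+h+h',\ -(a+h),\ -(a+h')$, with the first two nonnegative and the last two nonpositive, set
$$b=\tfrac12\int_0^1\!\!\int_0^1f''(a+sh+s'h')\,ds\,ds'.$$
Otherwise they are, up to a common sign, $a_1\ge a_2\ge a_3>0$ and $-\sum a_i$. Then set
$$b=\frac{f(a_1+a_2+a_3)-\sum f(a_i)}{2(a_1a_2+a_1a_3+a_2a_3)}.$$

In both cases $|b|\lesssim\|f''\|_\infty$. If $n_*=\max|n_i|\ge2K$, then also $|b|\lesssim\|f'\|_\infty/n_*$. Indeed, in the first case either $b=0$ or $|h|+|h'|\ge n_*/2$. In the second case the numerator is at most $2\|f'\|_\infty(a_2+a_3)$. Hence
$$|b|\lesssim (K/B)^2(K+n_*)^{-1}.$$
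Also $b=0$ if $\chi$ vanishes near all four frequencies.

With $n_{456}=n_4+n_5+n_6$, and sums over frequencies of total zero, the equation gives
$$\frac d{dt}\Big[\sum\chi|\hat u|^2-\frac16\sum b\prod_{i=1}^4\hat u(n_i)\Big]=-\frac{2i}9\sum b(n_1,n_2,n_3,n_{456})\,n_{456}\prod_{i=1}^6\hat u(n_i).$$
Every nonzero quartic or sextic term has two frequencies outside $\Gamma$. We estimate these two factors in $\ell^2$ and the others in $\ell^1$. This handles the quartic sum, and the sextic terms in which a third frequency exceeds $K_0$.

In the remaining terms exactly two frequencies $n,n'$ exceed $K_0$. They satisfy $|n+n'|\le4K_0$, and $b=0$ unless $|n|\ge B/2$. If both or neither occur among $n_4,n_5,n_6$, then $|n_{456}|\le3K_0$, which suffices. If only $n$ does, the definition of $b$ gives
$$\big|b\,n_{456}-\tfrac12\operatorname{sgn}(n)f'(n)\big|\lesssim KK_0/B^2 .$$
The main term cancels, up to the same error, when we symmetrize in $n$ and $n'$. ∎

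Now let $u$ be admissible. Until Step 6 of Section 4 we work on an interval $[0,T']\subset[0,1]$ on which
$$\|u(t)\|_{A^{1/3}}\le\|\Phi\|_{A^{1/3}}+2.\tag{H}$$

Apply Lemma 3 with $B=K/2$, $K_0=K^{1/2}$ and $\Gamma=[-K/20,K/20]$. For large $K$ this gives
$$\sup_t\|P_{>K}u\|_2\le\|P_{>K/2}u(0)\|_2+CK^{-1/12}\sup_t\|P_{>K/20}u\|_2 .$$
By iteration, for $0\le k\le k_*$, every fixed $j$, and $K\ge(1+\deg u^{(k)})^2$,
$$\|P_{>K}u\|_2\lesssim_jK^{-j}+\|u(0)-u^{(k)}\|_2 .\tag{3.1}$$
The last term is $\lesssim(\lambda_{k+1}/N_{k+1})^{1/2}$, and it vanishes if $k=k_*$.

Next fix a level, and let $\Gamma_j=\{\ell N+n:\ell\in\mathbb Z,\ |\ell|\le10^j,\ |n|\le10^j\theta N\}$. The spectrum of $u^{(k)}$ lies in $\Gamma_1$. Apply Lemma 3 with $\Gamma=\Gamma_j$, $\chi=1$ off $\Gamma_{j+1}$, $B=\theta N$, $K=C_jN$ and $K_0=N^{2/3}$. By (H), the factor in front of $\sup_t\|P_{\Gamma^c}u\|_2^2$ is $\lesssim_j N^{-1/45}$. After a fixed number $j$ of iterations we get $\|P_{\Gamma_j^c}u\|_2\lesssim N^{-200}$. It follows that
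$$\|P_{\Gamma_j^c}u\|_A+\|P_{\Gamma_j^c}P_{\le L_{k+1}}u\|_{A^2}\lesssim N^{-60}.\tag{3.2}$$
For the first norm, use Cauchy–Schwarz below frequency $N^{180}$ and (H) above it. For the second, split at $N^3$ and use (3.1).

From now on $\ell_0=3\cdot10^j$ and $B=\ell_0\theta N$. For $|\ell|\le\ell_0$, let $u_{[\ell]}$ and $G_\ell$ be the projections of $u$ and $u^3/3$ to $[\ell N-B,\ell N+B]$. Put
$$v=u_{[0]},\qquad q=u_{[1]},\qquad p=\sum_{\ell\ge2}u_{[\ell]},\qquad w=P_{\le L}u .$$
Then $(\partial_t+H\partial_x^2)u_{[\ell]}=\partial_x(G_\ell-\mu u_{[\ell]})$. By (3.2),
$$G_\ell=\tfrac13\sum_{\ell_1+\ell_2+\ell_3=\ell}u_{[\ell_1]}u_{[\ell_2]}u_{[\ell_3]}+O_A(N^{-60}).$$
In particular,
$$
\begin{aligned}
G_0&=v^3/3+2v|q|^2+2\operatorname{Re}(\bar q^2u_{[2]})+\cdots,\\
G_1&=(v^2+|q|^2)q+2v\bar q\,u_{[2]}+\bar q^2u_{[3]}+\cdots,
\end{aligned}\tag{3.3}
$$
where each omitted term is negligible or has two factors with $|\ell|\ge2$. Finally, (3.1) with index $k-1$ gives, for every fixed $\epsilon>0$,
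$$\|w\|_{H^{40}}\le M^C,\qquad\|P_{>N^\epsilon}u\|_2\preceq N^{-1/2}.\tag{3.4}$$

## 4. The structure of admissible solutions

The following description holds whether or not the waves break up.

**Proposition 4.** *There is $T=T(\Phi)\in(0,1]$ such that, for large $\nu_0$, every admissible solution exists on $[0,T]$ and satisfies (H). These solutions are uniformly bounded in $A^s$ for each $s<1/2$. At each level the following hold.*

*(a) Put $V=w^2-\langle w^2\rangle$ and $S=\frac12\partial^{-1}V+\frac14\int_0^t\langle V^2\rangle\,dt'$. Then*
$$q=N^{-1/2}e^{i(Nx-N^2t+S)}\big(z(t,x-2Nt)+O_A(\theta)\big),$$
*where $z(t,y)$ depends continuously on the $\zeta_j$ and satisfies*
$$iz_t+z_{yy}+(|z|^2-2\langle|z|^2\rangle)z=O_A(\theta),\qquad z(0)=z^{\rm in}.\tag{4.1}$$

*(b) We have $\|z\|_2^2=\|z^{\rm in}\|_2^2+O(\theta)$, and $z=z^\flat+O_A(\beta)$ with $\|z^\flat\|_{H^1}\lesssim\lambda^{3/2}$. Moreover*
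$$P_{>N^{1/10}}z=\beta\sum_{j\in\mathcal F}e^{i(jy-j^2t)}+O_A(\beta^3).$$

*(c) $\|p-N^{-1}vq^2\|_2\preceq\theta N^{-2}$.*

*(d) $\|P_{>N^\epsilon}v\|_2\preceq N^{-2}$ for every fixed $\epsilon>0$. Consequently $\|w\|_{H^{200}}\preceq1$.*

*Proof.* Assume (H) and fix a level. We first also assume
$$\|q\|_A\le\lambda^2N^{-1/2},\qquad\|P_{>N^{1/1000}}v\|_A+\|p\|_A\le N^{-5/4}.\tag{4.2}$$
These inequalities are strict at $t=0$.

**Step 1: test functions.** Fix $\epsilon>0$ and let $N^\epsilon\le K\le N$. Put $w_K=P_{\le K^{1/100}}u$, so that $w_N=w$. Define $V$ and $S$ from $w_K$ as in (a). By (3.2), (3.4) and (4.2), $\|u-w_K\|_A\le N^{-0.45}$. Hence
$$\partial_tw_K=X(w_K)+O_{A^{20}}(N^{-1/5}),\tag{4.3}$$
where $X(f)=-Hf_{xx}+P_{\le K^{1/100}}\partial_x(f^3/3-\mu f)$.

Let $\mathcal L=\partial_t-i\partial_x^2-V\partial_x$. For any function $g$,
$$\mathcal L(e^{iS}g)=e^{iS}(g_t-ig_{xx}+Qg),\qquad Q=iS_t+\tfrac12V_x-\tfrac i4V^2 .\tag{4.4}$$
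Let $Q_0$ be obtained from $Q$ by replacing $\partial_tw_K$ with $X(w_K)$. Both have mean zero. Put $a=-\frac12\partial^{-1}Q_0$ and, for $K/2\le n\le4K$,
$$e_n=e^{i(nx-n^2t+S)}(1+a/n).$$
Then $\mathcal Le_n=e^{i(nx-n^2t)}(R_0+R_1/n)$, with
$$R_0=e^{iS}(Q-Q_0)=O_A(N^{-1/5}),\qquad R_1=\mathcal L(e^{iS}a)=O_A(1).$$
By (2.1), all these amplitudes have frequency at most $K^{1/2}$, up to negligible errors. So if $f_t+Hf_{xx}=\partial_x(Vf+F)$, then up to a negligible error
$$\frac d{dt}\langle f\bar e_n\rangle=\langle F_x\bar e_n\rangle+\langle f\,\overline{\mathcal Le_n}\rangle.\tag{4.5}$$

**Step 2: proof of (a).** Take $K=N$ and $f=q$. We have $\mu-\langle w^2\rangle=2\langle|q|^2\rangle+O(N^{-5/2})$. So (3.3) gives
$$F=(|q|^2-2\langle|q|^2\rangle)q+O_A(N^{-7/4}),\qquad F_x=iNF+O_A(\theta N^{-1/2}).$$
For $|j|\le N/2$ define
$$\hat z(t,j)=N^{1/2}e^{-ij^2t}\big(\langle q\bar e_{N+j}\rangle+c_j\big),$$
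and set the other coefficients to zero. The constants $c_j$ are chosen so that $z(0)=z^{\rm in}$; they are $O_{\ell^1}(N^{-3/2})$. Now (a) follows from (4.5). By (4.4), the function $g=e^{-iS}q$ also satisfies
$$|g|=|q|,\qquad\|g\|_A+\|g_t-ig_{xx}\|_A\preceq N^{-1/2}.\tag{4.6}$$

**Step 3: proof of (b).** By (4.2), $\|z\|_A\preceq1$, so the mass estimate follows from (4.1). The variables $\omega_j=e^{ij^2t}\hat z(j)$ satisfy
$$\dot\omega_j=i\sum_{\substack{j_1-j_2+j_3=j\\ j_1,j_3\ne j}}e^{2i(j-j_1)(j-j_3)t}\omega_{j_1}\bar\omega_{j_2}\omega_{j_3}-i|\omega_j|^2\omega_j+O_{\ell^1}(\theta).$$
In particular $\|\dot\omega\|_{\ell^1}\preceq1$.

Let $\tau(R)=\sup_t\|P_{>R}z\|_A$, and consider $|j|>9R$. Terms with all three inputs above $R$ contribute $\lesssim\tau(R)^3$. Every other term has a phase of size at least $R$ and an input above $3R$. We integrate such terms by parts in time, using $\sum_{|j|>3R}|\dot\omega_j|\preceq\tau(R)+\theta$. This gives
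$$\sum_{|j|>9R}|\omega_j(t)-\omega_j(0)|\preceq\tau(R)^3+R^{-1}\tau(R)+\theta.\tag{4.7}$$

As long as $\tau(L)\le L^{-1/3}$, two applications give $\tau(9L)\preceq L^{-1}$ and $\tau(81L)\preceq L^{-2}=\beta$. Then $z^\flat=P_{\le81L}z$ solves the Galerkin truncation of the NLS with an error $O_{H^1}(L^{-1})$. The unforced truncation conserves $\|z^\flat_y\|_2^2-\frac12\langle|z^\flat|^4\rangle$, which is initially at most $C\lambda$. Since
$$\langle|z^\flat|^4\rangle\lesssim\|z^\flat\|_2^3\|z^\flat\|_{H^1}\lesssim\lambda^{3/2}\|z^\flat\|_{H^1},$$
we obtain $\|z^\flat\|_{H^1}\lesssim\lambda^{3/2}$. Hence $\tau(L)\preceq L^{-1/2}$, and the assumption on $\tau(L)$ persists by continuity. The last claim of (b) is (4.7) with $9R=N^{1/10}$.

**Step 4: proof of (c).** Write $u_{[\ell]}=e^{i\ell(Nx-N^2t)}U_\ell$. Put $y=(y_0,y_1)=(U_0,N^{1/2}U_1)$ and $\eta=N^2(U_\ell)_{2\le\ell\le\ell_0}$. Up to negligible errors, the equations take the form
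$$\dot y=\mathcal X(y,\eta),\qquad\dot\eta=-i\Omega\eta+\mathcal Y(y,\eta),\qquad\Omega=\operatorname{diag}(\ell(\ell-1)N^2).$$

Consider polynomial maps that are sums of boundedly many terms built from products, conjugations and Fourier multipliers. Say that such a map has *size* $\kappa$ if, in each term, the product of the bounds of the symbols is $\lesssim\kappa$. At points of $A$-norm $\preceq1$, its value is then $O_A(\kappa)$ and its derivative has norm $\preceq\kappa$ on $L^2$.

Each $U_\ell$ has degree at most $B$. Hence $\mathcal X$ has size $\theta N^2$, and so does
$$\mathcal Y-\big(2iN^2P_{\le B}(y_0y_1^2),0,\dots,0\big).$$
Define maps of $y$ by $\Sigma_0=0$ and
$$\Sigma_{j+1}=(i\Omega)^{-1}\big[\mathcal Y(y,\Sigma_j)-D\Sigma_j\,\mathcal X(y,\Sigma_j)\big].$$
By induction, $\Sigma_{j+1}-\Sigma_j$ has size $\theta^j$. Put $\Sigma=\Sigma_{30}$. Let $p^*$ correspond to $\Sigma(y)$ as $p$ corresponds to $\eta$. Then $p^*=N^{-1}vq^2+O_A(\theta N^{-2})$, and
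$$(\partial_t+i\Omega)(\eta-\Sigma)=\mathcal Y(y,\eta)-\mathcal Y(y,\Sigma)-D\Sigma\,[\mathcal X(y,\eta)-\mathcal X(y,\Sigma)]+O_A(N^{-1}).$$

Let $r=p-p^*$. The bracket has $L^2$ norm $\lesssim N^{3/2}\|r\|_2$. In the original variables we therefore have
$$r_t-ir_{xx}=\Pi\,\partial_x\big(\varrho(r+\bar r)\big)+O_{L^2}(N^{-1/2}\|r\|_2+N^{-3}).$$
Here $\Pi$ projects to the bands $\ell\ge2$. The real function $\varrho$ is the difference quotient of $u^3/3-\mu u$ between $v+2\operatorname{Re}(q+p)$ and $v+2\operatorname{Re}(q+p^*)$.

The first term on the right contributes exactly $2\operatorname{Im}\langle\varrho r^2\rangle$ to the derivative of $\sum n^{-1}|\hat r(n)|^2\asymp N^{-1}\|r\|_2^2$. Only frequencies of $\varrho$ above $3N$ enter. Those terms contain a factor $p$ or $p^*$, so they are $O_A(N^{-5/4})$. Since $\|r(0)\|_2\preceq\theta N^{-2}$, Gronwall's inequality proves (c).

**Step 5: proof of (d).** Now let $\tau(K)=\sup_t\|P_{>K}v\|_2$. Use (4.5) with $f=v$ and $N^\epsilon\le K\le B$. Put $r=v-w_K$. Then $K\|r\|_A\preceq N^{-1/4}$, by (4.2) if $K\ge N^{1/10}$ and by Step 1 otherwise.

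By (3.3) and (c), apart from a polynomial of degree at most $3K^{1/100}$,
$$F=2w_K|q|^2+\big(w_Kr+r^2/3+2|q|^2-\mu+\langle w_K^2\rangle\big)r+O_{L^2}(N^{-3}).$$
The polynomial contributes negligibly, as does the initial value $\langle v\bar e_n\rangle(0)$. By (3.4), $\mu-\langle w_K^2\rangle\preceq N^{-1}$. So the last two terms contribute $O_{\ell^2}(\theta\|r\|_2+N^{-2})$ to (4.5).

In the first term write $|q|^2=|g|^2$, using (4.6), and expand $g$ in the waves $e^{i(n'x-n'^2t)}$. The phase is $n^2-n_1^2+n_2^2$, where $n_1,n_2\asymp N$ and $|n_1-n_2-n|\lesssim K^{1/2}$. It has size $\asymp NK$. One integration by parts bounds the time integral by $O_{\ell^1}(K\cdot N^{-1}/(NK))=O_{\ell^1}(N^{-2})$.

The last term of (4.5), and the correction $a/n$ in $e_n$, contribute $O_{\ell^2}(K^{-1/5}\tau(K/4))$. We have thus bounded $P_{[K/2,4K]}(e^{-iS}v)$, and hence $P_{[K,2K]}v$. Summing over dyadic blocks,
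$$\tau(K)\preceq N^{-2}+\theta\,\tau(K^{1/100})+K^{-1/5}\tau(K/4).$$
Iterating the last term a bounded number of times gives $\tau(N^\epsilon)\preceq N^{-2}+\theta\,\tau(N^{\epsilon/200})$ for every $\epsilon>0$. Twenty iterations of this inequality prove the first claim of (d). The second follows because $\epsilon$ is arbitrary and $L^{200}=N^2$.

**Step 6: closing the assumptions.** By (a)–(d) and Cauchy–Schwarz,
$$\|q\|_A\lesssim\lambda^{3/2}N^{-1/2},\qquad\|P_{>N^{1/1000}}v\|_A+\|p\|_A\preceq N^{-3/2}.\tag{4.8}$$
So (4.2) holds as long as (H) does. With (3.2), this gives
$$\|P_{\le L_{k+1}}P_{>L_k}u\|_{A^s}\le N_k^{s-1/2+o(1)}\qquad(0\le s\le1/2).$$
By (3.1), the frequencies above $L_{k_*+1}$ contribute $o(1)$ in $A^1$. Those between a large constant $K_1$ and $L_1$ contribute at most $C/K_1+o(1)$. For the remaining ones, $|\partial_t\hat u(n)|\lesssim n^2$.

Choosing first $K_1$, then $T$, then $\nu_0$, we improve (H) and obtain the $A^s$ bounds. Under (H), (3.1) with $k=k_*$ bounds every Sobolev norm. So the smooth solution continues to time $T$. ∎

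## 5. The force exerted by one level on lower frequencies

Fix a level of an admissible solution, and define its *deficit*
$$d(t)=\sqrt\lambda-\operatorname{Re}\big(e^{i\lambda t}\hat z(t,0)\big).$$
Put
$$\psi=\partial^{-1}q,\quad\sigma=|q|^2,\quad I=\operatorname{Im}(\bar\psi q),\quad Z=|\psi|^2,\quad\xi=\partial^{-1}I,\quad I_0=\langle I(0)\rangle.$$
The function $I$ is the wave action density. The functions $\sigma,I,Z$ have degree at most $2B$, and
$$\sigma=O_A(N^{-1}),\qquad I=\sigma/N+O_A(\theta N^{-2}),\qquad Z=\sigma/N^2+O_A(\theta N^{-3}).\tag{5.1}$$

Call $F(t,x)$ *tame* in $H^j$ if $\|F\|_{H^j}\preceq1$ and $\|F(t)-F(t')\|_{H^j}\preceq\theta+|t-t'|$. Call it *slow* if $F$ and $F_t$ are tame. For $j\ge1$ both classes are closed under products. By (3.4) and (4.3), $w$ is slow in $H^{18}$.

**Proposition 5.** *There is a real continuous function $c(t)=c(0)+O(\theta/N)$, with $c(0)=O(1/N)$, for which the following holds. Let $\phi$ be real on $[0,T']\subset[0,T]$, and suppose*
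$$\|\phi\|_{H^{130}}+\|\phi_t\|_{H^{130}}\preceq1,\qquad\phi_t=\phi_1+O_{H^{10}}(\theta/N),$$
*with $\phi,\phi_1$ slow in $H^{10}$. Put $\kappa=16\beta^3N^{-3}$ and $\mathsf c=\cos J'(x-2Mt)$. Then*
$$\big[\mathfrak b\big]_0^{T'}=\int_0^{T'}\!\Big\langle w(\phi_t+H\phi_{xx})-\phi_x\Big((\tfrac13+I_0)w^3+(c-\mu)w+\kappa(\sqrt\lambda-d)\,\mathsf c\,w\Big)\Big\rangle dt+O(\beta^4N^{-3}),\tag{5.2}$$
*where*
$$
\begin{aligned}
\mathfrak b&=\big\langle v\phi-\xi v\phi_x-\tfrac12F_*\,\partial^{-2}Z\big\rangle,\\
F_*&=w\,\partial_x\phi_1-\partial_x\big((w^3-\mu w)\phi_x\big)+\phi_x\,\partial_x(w^3/3-\mu w-|D|w).
\end{aligned}
$$

*Proof.* Write $\iint F=\int_0^{T'}\langle F\rangle dt$. Let $\equiv$ mean equality up to $O(\theta N^{-3})$, measured in $L^2$ for functions.

**Step 1: two local conservation laws.** By (3.3) and Proposition 4(c),
$$G_0\equiv v^3/3+2\sigma v+2N^{-1}\sigma^2v,\tag{5.3}$$
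and $\psi_t=i\psi_{xx}+\mathcal V\psi_x+E$. Here $E=O_{L^2}(\theta N^{-5/2})$, and
$$\mathcal V=v^2-\mu+\sigma+2N^{-1}v^2\sigma=w^2-\mu+\sigma+O_A(N^{-3/2})$$
is real. Direct differentiation gives
$$
\begin{aligned}
I_t&=\partial_x\big(-2\sigma+\tfrac12Z_{xx}+\mathcal VI+\operatorname{Im}(\bar\psi E)\big)+2\operatorname{Im}(\bar Eq),\\
Z_t&=-2I_x+\mathcal VZ_x+2\operatorname{Re}(\bar\psi E).
\end{aligned}
$$
Hence $\langle I\rangle\equiv I_0$. With $c_1=\langle2\sigma-\mathcal VI\rangle$, we also get
$$2\sigma\equiv c_1-\xi_t+\tfrac12Z_{xx}+\mathcal VI,\qquad2\xi_{xx}\equiv-Z_t+(w^2-\mu)Z_x.\tag{5.4}$$
By Proposition 4(a,b), $c_1=c_1(0)+O(\theta/N)$.

**Step 2: averaging.** By (5.1) and (5.4),
$$Z-\langle Z\rangle\equiv-(2N)^{-1}\partial_t\partial^{-1}Z.$$
If $F$ is tame in $L^2$, freezing it on time intervals of length $\theta$ gives
$$\iint F(Z-\langle Z\rangle)\equiv0.\tag{5.5}$$
If $F$ is slow in $L^2$, solve the second relation of (5.4) for $\xi$, integrate by parts, and use (5.5). This gives
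$$\iint F\xi\equiv-\tfrac12\big[\langle F\,\partial^{-2}Z\rangle\big]_0^{T'}.\tag{5.6}$$
In particular, this integral is $O(N^{-3})$.

**Step 3: the effective nonlinearity.** We start from
$$\big[\langle v\phi\rangle\big]_0^{T'}=\iint \big[v(\phi_t+H\phi_{xx})-(G_0-\mu v)\phi_x\big].$$
The function $v-w$ is $O_{L^2}(N^{-2})$ and has frequencies between $L$ and $B$. So its pairing with any function that is $O_{H^{120}}(1)$ is $\equiv0$. We may therefore replace $v$ by $w$ on the right, except in the term $2\sigma v$ of (5.3).

In that term insert (5.4). The contribution of $Z_{xx}$ is $\equiv0$, by (5.5) and $Z_{xx}=O_A(\theta^2/N)$. Thus
$$\iint2\sigma v\phi_x\equiv-\big[\langle\xi v\phi_x\rangle\big]_0^{T'}+\iint\big[(c_1+\mathcal VI)w\phi_x+\xi w\,\partial_x\phi_1+\xi\phi_xv_t\big].\tag{5.7}$$
Here
$$\mathcal VI\equiv(I_0+\xi_x)(w^2-\mu)+N^{-1}\sigma^2.\tag{5.8}$$
Also $v_t=\partial_x\big(w^3/3-\mu w-|D|w+2\sigma w+O_{L^2}(\theta/N)\big)$ and $\partial_x(\xi\phi_x)=O_A(N^{-2})$. Hence
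$$\iint\xi\phi_xv_t\equiv\iint\big[\xi\phi_x\,\partial_x(w^3/3-\mu w-|D|w)-2\sigma\xi\,w\phi_{xx}-2\sigma\xi_x\,w\phi_x\big].$$
By (5.1) and (5.4),
$$2\sigma\xi\equiv c_1(0)\xi-\tfrac12(\xi^2)_t,\qquad-2\sigma\xi_x\equiv-2N^{-1}\sigma^2+2NI_0^2+2NI_0\xi_x.\tag{5.9}$$
The terms $c_1(0)\xi$ and $NI_0\xi_x$ contribute $O(N^{-4})$, by (5.6). So does $(\xi^2)_t$, after an integration by parts. The remaining terms linear in $\xi$ add up to $\iint F_*\xi$, to which (5.6) applies.

The coefficients of $N^{-1}\sigma^2w\phi_x$ from (5.3), (5.8) and (5.9) add up to
$$2+1-2=1.\tag{5.10}$$
We have therefore proved (5.2) with the expression multiplying $\phi_x$ replaced by
$$(\tfrac13+I_0)w^3+(c_1-\mu I_0+2NI_0^2-\mu)w+N^{-3}|z(t,x-2Nt)|^4w.$$
Set $c=c_1-\mu I_0+2NI_0^2+N^{-3}\langle|z|^4\rangle$.

**Step 4: the resonant part of $|z|^4$.** With $\omega_j=e^{ij^2t}\hat z(j)$,
$$|z(t,x-2Nt)|^4=\sum\omega_{j_1}\bar\omega_{j_2}\omega_{j_3}\bar\omega_{j_4}\,e^{i(nx-\Omega t)},$$
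where now $n=j_1-j_2+j_3-j_4$ and $\Omega=2Nn+j_1^2-j_2^2+j_3^2-j_4^2$. We must integrate the terms with $n\ne0$ against $w\phi_x$, up to an error $O(\beta^4)$.

Terms with $|n|>L$ contribute $O(1/N)$, by the smoothness of $w\phi_x$. Any set of terms with $|\Omega|\ge N$ also contributes $O(1/N)$, by integration by parts in time.

Call an index *high* if its modulus exceeds $N^{1/10}$. If at most one index is high, then all are at most $4N^{1/10}$, and $|\Omega|\ge N$. If at least two are high, Proposition 4(b) lets us replace every high $\omega_j$ by $\beta1_{\mathcal F}(j)$, at total cost $O(\beta^4)$.

The four numbers $a_\pm,b_\pm$ have widely different sizes, all much larger than $N^{1/10}$. So $|n|\le L$ forces the coefficient of each of them in $n$ to vanish. There are two possibilities.

- The high indices cancel in identical pairs. Then $n=0$ or $|\Omega|\ge N$.
- Up to conjugation, $\{j_1,j_3\}=\{a_\pm\pm J',\,b_\pm\pm J'\}$ and $\{j_2,j_4\}=\{a_\pm+b_\pm\pm J',\,j\}$, where $j$ is not high.

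In the second case (2.4) gives
$$n=\pm J'-j,\qquad\Omega=\pm2MJ'+\lambda-2Nj-j^2 .$$
Only $j=0$ survives. Summing over four orderings, two signs and the conjugate terms gives
$$16\beta^3\operatorname{Re}\big(e^{i\lambda t}\hat z(t,0)\big)\cos J'(x-2Mt).$$
Since $\theta\le\beta^4$, this proves (5.2). ∎

*Remark (not used below).* For the derivative NLS, the corresponding formal computation gives $1+1-2=0$ in place of (5.10). This is where the two equations differ.

## 6. The adjoint equation at an intact level

At level $k$ put $\Theta=Nx-N^2t-\lambda t+S$ and
$$\Delta_k(u)=\sup_{0\le t\le t_k}\big\|N^{1/2}e^{-i\Theta}q-\sqrt\lambda\big\|_A .$$
We take $\nu_0$ so large that $t_1\le T$. Then $\Delta_k$ is a continuous functional of $u\in C([0,T];A)$. Level $k$ is *intact* if $\Delta_k(u)\le1$, and *broken* otherwise.

**Proposition 6.** *Let $u,\tilde u$ be admissible, with the same $u^{(k-1)}$ and with $|\mu-\tilde\mu|\le N^{-10}$. Suppose level $k$ is intact for both. Let $U,\tilde U$ be their projections to $|n|\le L_{k+1}$. Let $\rho$ be real, smooth in $x$ and $C^1$ in $t$, with*
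$$\big\|\rho+\mu-\tfrac13(U^2+U\tilde U+\tilde U^2)\big\|_{A^1}\le N^{-1}.$$
*Put $g=(1+i)e^{-\lambda t}e^{i\Theta}\cos J(x-2Nt)$. Then the equation*
$$\phi_t+H\phi_{xx}=\rho\phi_x\tag{6.1}$$
*has a real solution on $[0,t_k]$ such that $\phi(t_k)$ has mean zero and degree at most $4N$, and*
$$\|\phi-2\operatorname{Re}g\|_{\dot H^{1/2}}\le\lambda^{-1/4}N^{1/2}e^{-\lambda t},\tag{6.2}$$
$$\big\langle\tilde U\cos J(x-2Nt)\,\phi_x\big\rangle=-(1+o(1))\sqrt{\lambda N}\,e^{-\lambda t}.\tag{6.3}$$

*Proof.* Powers of $\lambda$ matter here, so we track them explicitly. We use the algebra norm $\|F\|_*=\sum(1+|n|/N)|\hat F(n)|$, which satisfies $\|F\|_{\dot H^{1/2}}\le N^{1/2}\|F\|_*$. Put $\mathcal D=\partial_t-i\partial_x^2$.

**Step 1: the coefficient.** By (3.3) and (4.8), both $w$ and $\tilde w$ solve $w_t=X(w)+O_{L^2}(L/N)$, with the same initial value. The usual $L^2$ estimate for their difference has growth rate $M^C$, and $M^Ct_k\le1$. Hence $\|w-\tilde w\|_A\le N^{-9/10}$.

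Let $\rho_0=\frac13(w^2+w\tilde w+\tilde w^2)$. Redefine $V=\rho_0-\langle\rho_0\rangle$, and define $S,\Theta,g$ from this $V$. The new phase differs from the phases of $u$ and $\tilde u$ by $\lesssim N^{-9/10}$ in $A^1$, which is harmless in (6.2). Since the level is intact, both $q$ and $\tilde q$ are within $CN^{-1/2}$ of $\sqrt{\lambda/N}\,e^{i\Theta}$ in $\|\cdot\|_*$.

We have $\langle\rho_0\rangle=\frac12\langle w^2+\tilde w^2\rangle-\frac16\|w-\tilde w\|_2^2$. So $\langle\rho_0\rangle-\mu$ equals $-2\lambda/N$ up to $C\sqrt\lambda/N$. This cancels the main part of $\frac23(|q|^2+\operatorname{Re}(q\bar{\tilde q})+|\tilde q|^2)$. With (3.2) and (4.8) we obtain
$$\rho=V+2\operatorname{Re}\rho_1+2\lambda N^{-1}\cos2\Theta+\rho_2,\qquad\rho_1=\tfrac13\big((2w+\tilde w)q+(w+2\tilde w)\tilde q\big),$$
where
$$\|\rho\|_*\lesssim1,\qquad\|\rho_1\|_*\lesssim\sqrt{\lambda/N},\qquad\|\mathcal D\rho_1\|_*\le M^C\sqrt{\lambda N},\qquad\|\rho_2\|_*\lesssim\sqrt\lambda/N .$$
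The third bound follows from the equations for $w$ and $q$. The spectrum of $\rho_1$ lies in $[N/2,3N/2]$.

**Step 2: a sharp growth bound.** For any real solution of (6.1), put $\phi_+=P_+\phi$, $h=\partial_x\phi_+$ and $\mathcal E=\|\phi_+\|_{\dot H^{1/2}}^2$. Then
$$\dot{\mathcal E}=2\operatorname{Im}\langle\rho h^2\rangle .$$
In general $|\langle Fh^2\rangle|\le\|F\|_{A^1}\mathcal E$. So $V$ and $\rho_2$ contribute at most $C\sqrt\lambda\,\mathcal E$.

For the cosine, only $e^{-2i\Theta}$ matters. Written in terms of $|D|^{1/2}\phi_+$, the form $\langle e^{-2i\Theta}h^2\rangle$ has symbol $-\sqrt{n_1n_2}$. By (2.1) we may assume $|n_1+n_2-2N|\le L^2$. Replace $\sqrt{n_1n_2}$ by $\sqrt{n_1(2N-n_1)_+}\le N$, with error $\lesssim N^{1/2}L$. Cauchy–Schwarz in physical space then bounds the contribution of the cosine by $2\lambda(1+N^{-1/3})\mathcal E$.

To remove $\rho_1$, use the identity
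$$\frac d{dt}\langle\bar\rho_1\phi_+^2\rangle=-2i\langle\bar\rho_1h^2\rangle+\langle\overline{\mathcal D\rho_1}\,\phi_+^2\rangle+2\langle\bar\rho_1\phi_+P_+(\rho\phi_x)\rangle .$$
In the second term, one factor $\phi_+$ has frequency at least $N/4$. In the third, $\|P_{\le2N}(\rho\phi_x)\|_2\lesssim(N\mathcal E)^{1/2}$. Both terms are therefore at most $M^C\sqrt\lambda\,\mathcal E$.

So $\mathcal E'=\mathcal E-\operatorname{Re}\langle\bar\rho_1\phi_+^2\rangle$ satisfies $|\mathcal E'-\mathcal E|\le N^{-1/2}\mathcal E$ and $|\partial_t\mathcal E'|\le(2\lambda+\lambda^{2/3})\mathcal E'$. Since $\lambda^{2/3}t_k\le1$,
$$\|\phi(t)\|_{\dot H^{1/2}}\le2e^{\lambda(t'-t)}\|\phi(t')\|_{\dot H^{1/2}}\qquad(0\le t\le t'\le t_k).\tag{6.4}$$

**Step 3: an approximate solution.** By (4.4) and $J^2=\lambda$,
$$(\mathcal D-V\partial_x)g=-\lambda g+Qg,\qquad\|Q\|_*\le M^C.$$
Also $-i\lambda e^{2i\Theta}\bar g=-\lambda g$. Thus $(\mathcal D-V\partial_x)g$ equals $\lambda N^{-1}e^{2i\Theta}\bar g_x$ up to $M^Ce^{-\lambda t}$ in $\|\cdot\|_*$.

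The other large terms of $P_+(\rho\cdot2\operatorname{Re}g_x)$ are
$$\rho_1g_x+P_+(\bar\rho_1g_x+\rho_1\bar g_x)+i\lambda e^{2i\Theta}g.\tag{6.5}$$
Put $f=\partial^{-1}\rho_1$ and
$$g'=\tfrac i2fg+\tfrac i2\partial^{-1}P_+(\bar fg_x+\bar gf_x)+\tfrac{\lambda}{6N^2}e^{2i\Theta}g .$$
We use $\|\mathcal Dg\|_*\lesssim Ne^{-\lambda t}$ and the identities
$$
\begin{aligned}
\mathcal D(FG)&=(\mathcal DF)G+F\,\mathcal DG-2iF_xG_x,\\
\mathcal D(\bar FG)&=\overline{\mathcal DF}\,G+\bar F\,\mathcal DG-2i\partial_x(\bar F_xG).
\end{aligned}
$$
On $e^{2i\Theta}g$, the operator $\mathcal D$ acts as $6iN^2$ up to $CNJe^{-\lambda t}$ in $\|\cdot\|_*$. It follows that $\mathcal Dg'$ equals (6.5) up to $M^C\sqrt{\lambda N}e^{-\lambda t}$ in $\dot H^{1/2}$.

Moreover $\|g'_x\|_*\lesssim\sqrt{\lambda/N}e^{-\lambda t}$ and $\|\rho_2g_x\|_*\lesssim\sqrt\lambda e^{-\lambda t}$. Hence $\phi^a=2\operatorname{Re}P_{(0,4N]}(g+g')$ solves (6.1) with an error at most $M^C\sqrt{\lambda N}e^{-\lambda t}$ in $\dot H^{1/2}$. The projection is harmless by (2.1).

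Let $\phi$ solve (6.1) with $\phi(t_k)=\phi^a(t_k)$. By (6.4) and Duhamel's formula,
$$\|\phi-\phi^a\|_{\dot H^{1/2}}\le t_kM^C\sqrt{\lambda N}e^{-\lambda t}.$$
This proves (6.2).

Finally, $\|\tilde U\cos J(x-2Nt)\|_{\dot H^{1/2}}\lesssim\sqrt\lambda$. So in (6.3) we may replace $\phi$ by $2\operatorname{Re}g$. The main term is then $\sqrt{\lambda N}e^{-\lambda t}\operatorname{Re}(i(1+i))$, as claimed. ∎

## 7. Proof of Theorem 1

### 7.1. A solution in which no wave breaks up

**Lemma 7.** *For every $k_*$ there is an admissible solution such that, at every level and on all of $[0,T]$,*
$$\|z-\sqrt\lambda e^{-i\lambda t}\|_A\preceq\beta.\tag{7.1}$$

*Proof.* Write $z=e^{-i\lambda t}(\sqrt\lambda+a+ib)$ with $a,b$ real. The linear part of (4.1) is
$$\dot a_j=j^2b_j,\quad\dot b_j=(2\lambda-j^2)a_j\quad(j\ne0),\qquad\dot a_0=0,\quad\dot b_0=-2\lambda a_0,$$
where subscripts denote Fourier coefficients. Note that $2\lambda$ is not a square.

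For $0<j<\sqrt{2\lambda}$, the coordinate $\alpha_j=\gamma_ja_j+j^2b_j$ grows at rate $\gamma_j=j\sqrt{2\lambda-j^2}\ge1$. On the invariant subspace where all $\alpha_j$ vanish, the linear flow has norm at most $\lambda^C$ in $A$ for $0\le t\le1$.

At each level take $\zeta_k$ in the unstable subspace, with Euclidean norm $|\alpha(0)|\le\beta$. The parameters then range over a product $\mathbb B$ of $k_*$ balls. As long as $|\alpha|\le\beta$ at a given level, Duhamel's formula and continuity give $\|a+ib\|_A\preceq\beta$. Hence
$$\tfrac d{dt}|\alpha|^2\ge2|\alpha|^2-N^{o(1)}\beta^3,$$
which is positive when $|\alpha|=\beta$.

So the unstable coordinates leave $\mathbb B$ as soon as they touch its boundary. If they left $\mathbb B$ during $[0,T]$ for every choice of parameters, the exit point would define a continuous retraction of $\mathbb B$ onto $\partial\mathbb B$. This is impossible. ∎

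Let $u$ be this solution. Let $\tilde u$ be the admissible solution obtained by changing only the top level:
$$\tilde\zeta_{k_*}=\zeta_{k_*}+\varepsilon(1+i)\cos J_{k_*}x,\qquad\varepsilon=1/N_{k_*+1}.$$
The initial values of $u$ and $\tilde u$ differ by $\lesssim\varepsilon$ in $A$, and so do their masses. This is negligible at every level. We show by downward induction that **every level of $\tilde u$ is broken**.

### 7.2. The top level breaks

Suppose level $k=k_*$ of $\tilde u$ is intact. Put $\check u(t,x)=\tilde u(t,x+(\tilde\mu-\mu)t)$ and $h=\check u-u$. Then
$$h_t+Hh_{xx}=\partial_x(\rho h),\qquad\rho=\tfrac13(u^2+u\check u+\check u^2)-\mu .$$
By (3.1), Proposition 6 applies to this $\rho$. The pairing $\langle h\phi\rangle$ is constant in time.

Initially $h=\varepsilon N^{-1/2}(2\operatorname{Re}g+O_A(1/N))$, with spectrum in $|n|\ge N/2$. By (6.2), the pairing equals $(2+o(1))\varepsilon N^{-1/2}$. At time $t_k$ it is $\lesssim N^{1/2}e^{-\lambda t_k}$. This contradicts (2.3).

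### 7.3. If level $k+1$ breaks, so does level $k$

Suppose that level $k+1$ of $\tilde u$ is broken and level $k$ is intact. In this subsection, symbols without an index, and the notations $\preceq$ and $O$, refer to level $k+1$. Thus $w,\tilde w$ are the functions $U,\tilde U$ of Proposition 6 at level $k$.

**The deficit has a sign.** By (7.1), $d=O(\beta)$. By (7.1) at $t=0$ and Proposition 4(b), $\|\tilde z\|_2^2=\lambda+O(\beta)$. Therefore
$$2\sqrt\lambda\,\tilde d=\|\tilde z-\sqrt\lambda e^{-i\lambda t}\|_2^2+O(\beta).\tag{7.2}$$
At some time in $[0,t_{k+1}]$ we have $\|\tilde z^\flat-\sqrt\lambda e^{-i\lambda t}\|_A\ge1/2$. Since $\|f\|_A^2\lesssim\|f\|_2\|f\|_{H^1}$, it follows that $\tilde d\gtrsim\lambda^{-7/2}$ at that time. Also $|\partial_t\tilde d|\preceq1$ and $\lambda_kt_{k+1}\le1$. Together with (7.2), this gives
$$\tilde d\ge-N^{o(1)}\beta,\qquad\int_0^{t_k}e^{-\lambda_kt}\max(\tilde d,0)\,dt\ge N^{-o(1)}.\tag{7.3}$$

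**The test function.** Let $c,\tilde c$ be given by Proposition 5. Put $x_0(t)=\int_0^tc$ and $W(t,x)=w(t,x-x_0(t))$. Define $\tilde x_0,\tilde W$ in the same way. Set
$$\rho=(\tfrac13+I_0)(W^2+W\tilde W+\tilde W^2)-\mu+\kappa\sqrt\lambda\,\mathsf c,\qquad\mathsf c=\cos J_k(x-2N_kt).$$
The quantities $x_0,\tilde x_0,I_0,\kappa$ are all $O(1/N)$. So Proposition 6 applies at level $k$. Let $\phi$ be the resulting solution.

We check its regularity. We have $\|\rho\|_\infty\lesssim1$ and $\|\rho\|_{H^{200}}\preceq1$, and $\rho$ is slow in $H^{17}$. Also $\|\phi\|_2\preceq1$, by (6.2) and the equation for $\langle\phi\rangle$.

Let $j=150$ and $f=\partial_x^{j-1}\phi$. Up to errors $O(\|\phi\|_{H^j}\|\phi\|_{H^{j-1}})$, integration by parts gives
$$\tfrac d{dt}\|f_x\|_2^2=(2j-1)\langle\rho_xf_x^2\rangle,\qquad\tfrac d{dt}\langle\rho fHf_x\rangle=2\langle\rho_xf_x^2\rangle+R,$$
with $|R|\lesssim\|\rho\|_\infty^2\|f_x\|_2^2$. Here we used that $(Hf_x)^2-f_x^2$ contains only products of frequencies of equal sign.

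Apply interpolation and Gronwall's inequality to $\|f_x\|_2^2-(j-\frac12)\langle\rho fHf_x\rangle$, backward from $t_k$. This gives $\|\phi\|_{H^{150}}\preceq1$. By (6.1), $\|\phi_t\|_{H^{148}}\preceq1$, and $\phi,\phi_t$ are slow in $H^{15}$.

**The contradiction.** Apply Proposition 5 to $u$ on $[0,t_k]$, with test function $\phi(t,x+x_0(t))$ and
$$\phi_1=(\phi_t+c(0)\phi_x)(t,x+x_0(t)).$$
The term with $c$ cancels, and translating $\mathsf c$ costs $O(N^{-4})$. We get
$$\big[\mathfrak b\big]_0^{t_k}=\int_0^{t_k}\Big\langle\phi_x\Big(\rho W-(\tfrac13+I_0)W^3+\mu W-\kappa(\sqrt\lambda-d)\mathsf cW\Big)\Big\rangle dt+O(\beta^4N^{-3}).$$
Subtract the same identity for $\tilde u$. The differences $\mu-\tilde\mu$ and $I_0-\tilde I_0$ are negligible.

The boundary terms at $t_k$ are negligible, because $e^{-\lambda_kt_k}$ is. At $t=0$ the two data agree up to a negligible error, the test functions agree, and the two functions $\phi_1$ differ by $O(1/N)$. So the boundary terms there differ by $O(N^{-4})$.

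By the choice of $\rho$, only the deficits remain:
$$\kappa\int_0^{t_k}\big\langle(dW-\tilde d\,\tilde W)\,\mathsf c\,\phi_x\big\rangle dt=O(\beta^4N^{-3}).$$
Since $\kappa=16\beta^3N^{-3}$ and $d=O(\beta)$,
$$\int_0^{t_k}\tilde d\,\langle\tilde W\mathsf c\,\phi_x\rangle\,dt=O(\beta).$$
Now $\tilde W-\tilde w=O_{H^1}(1/N)$. So by (6.2) and (6.3),
$$\langle\tilde W\mathsf c\,\phi_x\rangle=-(1+o(1))\sqrt{\lambda_kN_k}\,e^{-\lambda_kt}.$$
By (7.3), the last integral has modulus at least $N^{-o(1)}$. This is impossible, since $\beta=N^{-1/50}$. Hence level $k$ is broken.

### 7.4. Passing to the limit

For each $k_*$ we now have smooth solutions $u^{k_*},\tilde u^{k_*}$ on $[0,T]$ with
$$\Delta_k(u^{k_*})\le\tfrac12,\qquad\Delta_k(\tilde u^{k_*})>1\qquad(1\le k\le k_*).$$
The difference of their initial values tends to zero. By Proposition 4 they are bounded in $A^s$ for every $s<1/2$. By the equation they are uniformly Lipschitz in time with values in $A^{-2}$.

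By Arzelà–Ascoli, along a subsequence they converge to limits $u,\tilde u$, in $C([0,T];A^s)$ for every $s<1/2$. The limits solve (2.2) and have the same initial value. By (2.5), this value is within $\delta$ of $\Phi$ in $A^{s_0}$ if $\nu_0$ is large.

By continuity, $\Delta_k(u)\le\frac12$ and $\Delta_k(\tilde u)\ge1$ for every $k$. So $u$ and $\tilde u$ differ on each interval $[0,t_k]$, and $t_k\to0$.

To obtain a continuum, fix $r\in[\frac12,1]$. For each $k_*$, the intermediate value theorem gives $\varepsilon\in[0,1/N_{k_*+1}]$ for which the perturbed solution has $\Delta_1=r$. A further subsequence converges to a solution with the same datum as $u$ and with $\Delta_1=r$.

Finally, the masses of all these approximating sequences converge to the same number. Undoing the translation that led to (2.2) therefore preserves both convergence and distinctness. This proves Theorem 1. ∎
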